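\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cF}{\mathscr F}
\newcommand{\cT}{\mathcal T}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
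\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gv}{\operatorname{gv}}
\newcommand{\GV}{\operatorname{GV}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\BG}{B\overline\Gamma_1}

\title[Discontinuous Invariants of Real Analytic Foliations]{Dilogarithmic Periods and Morita's Discontinuous Invariants of Real Analytic Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57R32; Secondary 57R30, 58H10, 11J72, 11G55, 20G10}
\keywords{Godbillon--Vey class, discontinuous invariants, real analytic foliations, foliated cobordism, dilogarithm}

\begin{document}

\begin{abstract}
The Godbillon--Vey class of a codimension-one foliation gives rise to
invariants of $3d$-dimensional cycles, with values in the $d$th exterior
power of $\R$ over $\Q$. Morita asked whether these discontinuous
invariants are non-trivial for $d\ge2$. We prove that all of them are
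non-trivial already for real analytic foliations of closed manifolds.
For transversely projective foliations their values span exactly the
exterior powers of the space of Godbillon--Vey periods. We show that this
space has infinite dimension by a transcendence argument for dilogarithms
parametrised by roots of unity. Applications concern foliated cobordism
and the homology of the group of analytic diffeomorphisms of the circle.
\end{abstract}
\maketitle

\section*{Introduction}
A co-oriented codimension-one foliation $\cF$ of a closed manifold $M$ has
a Godbillon--Vey class $\gv(\cF)\in H^3(M;\R)$. Its square is zero, so its
powers give no characteristic numbers beyond dimension three. Morita
\cite{Morita} observed that higher products reappear when $\R$ is regarded
as a vector space over $\Q$. Write $\gv(\cF)=\sum_iv_iu_i$, with
$v_i\in\R$ and $u_i\in H^3(M;\Q)$. For $z\in H_{3d}(M;\Q)$, put
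\[
\GV_d(z)=\sum_{i_1<\cdots<i_d}\langle u_{i_1}\cdots u_{i_d},z\rangle\,
v_{i_1}\wedge\cdots\wedge v_{i_d}\ \in\ \textstyle\bigwedge^d_\Q\R .
\]
This is the $d$th \emph{discontinuous invariant}. It is induced by the
map $\gv:\BG\to K(\R,3)$, where $\BG$ is Haefliger's classifying space
and $\R$ is discrete. If $M$ is oriented of dimension $3d$, we write
$\GV_d(M,\cF)$ for its value on the fundamental class.

Thurston proved that $\GV_1$ takes every real value \cite{Thurston}.
Morita asked whether $\GV_d$ is non-trivial for $d\ge2$. A nonzero value
requires two things of a single foliation. Its Godbillon--Vey class must
have $d$ rationally independent periods, and the rational classes which
carry them must have a nonzero cup product. Connected sums of
three-dimensional cycles supply the first property but not the second.

The question is most restrictive for real analytic foliations. These
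admit no Reeb components and no local modifications by bump functions, and
their classifying space $\BG^\omega$ is aspherical \cite{Haefliger}.
We answer it in this class, and therefore in every class of
differentiability in which the invariants are defined.

\begin{theorema}
For every $d\ge2$ there is a closed oriented manifold $M$ of dimension
$3d$ with a co-oriented real analytic foliation $\cF$ of codimension one
such that $\GV_d(M,\cF)\ne0$. The foliation may be chosen transversely
projective and transverse to the fibres of a circle bundle. For fixed
$d$, the invariants of such foliations span a subspace of infinite
dimension in $\bigwedge^d_\Q\R$.
\end{theorema}

\subsection*{Projective foliations and their periods}
Let $G=\SL_2(\R)$ act on the circle $S$ of rays in $\R^2$. Its universal
cover $\widetilde G$ acts analytically on $\widetilde S\simeq\R$.
Homology and classifying spaces of groups always refer to the discrete
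topology. Co-oriented transversely projective foliations are classified
by maps to $B\widetilde G$, and the action gives a map
$B\widetilde G\to\BG^\omega$. The \emph{period space} is the rational
vector space
\[
V=\gv\bigl(H_3(\widetilde G;\Q)\bigr)\subset\R .
\]
The two requirements above are met by the following two theorems.

\begin{theoremb}
For every $d\ge1$, the image of
$\GV_d:H_{3d}(\widetilde G;\Q)\to\bigwedge^d_\Q\R$ is $\bigwedge^d_\Q V$.
\end{theoremb}

The cup products come from $\SL_2$ of a real number field. The given real
place defines the foliation. The complex places supply an exterior algebra
of classes of degree three, and the Godbillon--Vey class has components
along them.

\begin{theoremc}
The period space $V$ has countably infinite dimension over $\Q$.
\end{theoremc}

Projective foliations have no continuously varying periods, so
Theorem~C is an arithmetic statement. We exhibit a dilogarithmic function
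whose values at rational points near zero belong to $V$, and apply the
method of auxiliary functions to several of its translates. The gain
comes from counting roots of unity: about $q^2$ of them have order at
most $q$, while each has degree at most $q$. A Schwarz lemma with a
polynomial parameter removes the logarithms in the first derivatives.
The coordinates of a hypothetical finite basis of $V$ are then eliminated
one at a time.

Since $V$ is countable, these examples cannot show that $\GV_d$ is
surjective in the analytic class for $d\ge2$. We do not decide that
question.

\medskip
For $d=1$, surjectivity on $H_3(\BG^\omega;\Z)$ is due to Thurston, and
Kitano, Mitsumatsu and Morita recently constructed a splitting
\cite{KMM}. For piecewise linear foliations, Tsuboi found instead a
rationality phenomenon for the periods \cite{Tsuboi}. Rigidity of the
projective Godbillon--Vey class is due to Brooks and Goldman \cite{BG}.
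We use the computation of Borel and Yang \cite{BY} and the dilogarithm
formula of Dupont \cite{Dupont}. Theorem~C is related to the rationality
question of Cheeger and Simons \cite{CS}, and is predicted by
Ramakrishnan's conjecture on the injectivity of the regulator
\cite{Ramakrishnan}; no conjecture is assumed here. For dimension bounds
on Hurwitz zeta values, see \cite{LaiLi}. The auxiliary construction
follows Gelfond's method, and successive elimination is familiar from
criteria for algebraic independence \cite{Chudnovsky,Philippon}. The zero
estimate is a Wronskian argument as in \cite{BB}. The use of Riesz
measures is in the spirit of \cite{ES}.

\medskip
Section~\ref{sec:projective} proves Theorem~B, and
Section~\ref{sec:dilog} constructs the dilogarithmic periods.
Sections~\ref{sec:estimates} and~\ref{sec:elimination} contain the
transcendence argument and prove Theorem~C.
Section~\ref{sec:applications} proves Theorem~A and gives its
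homological consequences.

\section{Projective foliations and cup products}\label{sec:projective}
For a number field $K\subset\R$, put $\Gamma_K=\SL_2(K)$, and let
$\widetilde\Gamma_K$ be its inverse image in $\widetilde G$. Write
$V_K=\gv(H_3(\widetilde\Gamma_K;\Q))$. The projection
$p:B\widetilde\Gamma_K\to B\Gamma_K$ is, up to homotopy, the flat circle
bundle $E\Gamma_K\times_{\Gamma_K}S$. Denote its Euler class by $\eu$.
Let $\widehat c:H_3(\SL_2(\C);\Z)\to\C/\Z$ be the second Cheeger--Simons
class \cite{CS}. We use the same symbol for its rational extension, with
values in $\C/\Q$.

\subsection{The Godbillon--Vey form}
The following facts are classical; see \cite{BG,Dupont}. Signs depend
only on conventions.

\begin{lemma}\label{lem:gv}
\begin{enumerate}[(i)]
\item On $H_3(\widetilde G;\Q)$ we have
$\gv\equiv\pm16\pi^2\,\widehat c\pmod{\pi^2\Q}$.
\item Integration along the fibre gives $p_!\gv=\pm16\pi^2\eu$.
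\item The space $V$ is the directed union of the spaces $V_K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $N$ be a manifold with a homomorphism $\pi_1N\to\widetilde G$. The
bundle $(\widetilde N\times\widetilde G)/\pi_1N$ is homotopy equivalent
to $N$ and carries the Maurer--Cartan form
\[
A=\begin{pmatrix}a&b\\c&-a\end{pmatrix},\qquad
da=-b\wedge c,\quad db=-2a\wedge b,\quad dc=2a\wedge c .
\]
The projective foliation is $c=0$. Its Godbillon--Vey form is
$4a\wedge da=-\frac23\tr A^3$. The Chern--Simons form of the flat
connection $A$ is $\pm\tr A^3/24\pi^2$, which proves (i).

For a homomorphism $\pi_1N\to G$, the same forms exist on the associated
principal $G$-bundle. The form $\varphi=(b-c)/2$ is a connection for the
right action of $\operatorname{SO}(2)$, with period $\pm2\pi$ on its
orbits. The structure equations give
$4a\wedge da=-4\varphi\wedge d\varphi$. Since $d\varphi$ represents
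$\pm2\pi\eu$, we obtain (ii).

A class in $H_3(\widetilde G;\Q)$ is a rational multiple of one
represented by a closed oriented three-manifold $N$. The real algebraic
set $\Hom(\pi_1N,G)$ is defined over $\Q$. Hence each of its points is
joined by a piecewise smooth path to a point with real algebraic
coordinates. The path lifts to $\widetilde G$, starting at the given
homomorphism. Choosing sections gives a path of flat connection forms
on $N$, along which
\[
\tfrac{d}{dt}\tr A^3=3\tr(\dot A\wedge A^2)=-3\,d\tr(\dot A\wedge A).
\]
The period is therefore unchanged, proving (iii).
\end{proof}

\subsection{The cohomology of the arithmetic groups}
We use the theorem of Borel and Yang \cite{BY}: for a connected, simply
connected, absolutely almost simple group $\mathbf G$ over a number field
$L$, restriction from the continuous real cohomology of
$\mathbf G(L\otimes_\Q\R)$ to $H^*(\mathbf G(L);\R)$ is an isomorphism.
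By van Est's theorem, the continuous cohomology rings of $\SL_2(\R)$ and
$\SL_2(\C)$ are those of $S^2$ and $S^3$. Thus
\begin{equation}\label{eq:BY}
H^*(\SL_2(L);\R)=
\bigotimes_{v\text{ real}}\R[\eu_v]/(\eu_v^2)\ \otimes\
\bigwedge\bigl(\operatorname{vol}_v:v\text{ complex}\bigr).
\end{equation}
Here $\eu_v$ is the Euler class at the place $v$, and
$\operatorname{vol}_v$ is the hyperbolic volume class, of degree three.
The cohomology has finite dimension, so it is obtained from rational
cohomology by extension of scalars.

\begin{proposition}\label{prop:cup}
Let $K\subset\R$ be a number field. There are a rational basis
$v_0=\pm16\pi^2,v_1,\ldots,v_l$ of $V_K$, a class
$u\in H^3(\widetilde\Gamma_K;\Q)$ and classes
$x_1,\ldots,x_l\in H^3(\Gamma_K;\Q)$ such that
\[
\gv=v_0u+\sum_{i=1}^lv_i\,p^*x_i,\qquad p_!u=\eu .
\]
For $I\subset\{1,\ldots,l\}$, let $x_I$ be the ordered product of the
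$x_i$, $i\in I$. The classes $\eu\cdot x_I$ are linearly independent, and
so are the classes $p^*x_I$, $u\cdot p^*x_I$.
\end{proposition}
\begin{proof}
Since $\eu^2=0$, the Gysin sequence gives a rational class $u$ with
$p_!u=\eu$. By Lemma~\ref{lem:gv}(ii), $\gv-v_0u=p^*x$ for some
$x\in H^3(\Gamma_K;\R)$. Write $x=\sum_{i=0}^lv_ix_i$, with rational
classes $x_i$, rationally independent numbers $v_0,\ldots,v_l$, and $l$
minimal. Minimality makes $x_1,\ldots,x_l$ linearly independent. Replace
$u$ by $u+p^*x_0$.

By \eqref{eq:BY}, the $x_i$ are independent linear combinations of the
volume classes. Hence the $\eu\cdot x_I$ are independent, and the $x_I$
are independent modulo the ideal $(\eu)=\ker p^*$. Suppose
$u\cdot p^*\alpha+p^*\beta=0$, with $\alpha,\beta$ in the span of the
$x_I$. Applying $p_!$ gives $\alpha=0$, and then $\beta=0$. In particular
$u,p^*x_1,\ldots,p^*x_l$ are independent, so the periods of $\gv$ span
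exactly $\Q v_0+\cdots+\Q v_l$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The $d$-fold products of distinct classes among
$u,p^*x_1,\ldots,p^*x_l$ are independent. Evaluating on dual homology
classes shows that $\GV_d$ maps $H_{3d}(\widetilde\Gamma_K;\Q)$ onto
$\bigwedge^dV_K$. By Lemma~\ref{lem:gv}(iii), these spaces exhaust
$\bigwedge^dV$. Conversely, on any finite complex mapping to
$B\widetilde G$, the class $\gv$ is a combination of rational classes
with coefficients in $V$. Thus every value of $\GV_d$ lies in
$\bigwedge^dV$.
\end{proof}

\section{A dilogarithmic family of periods}\label{sec:dilog}
From now on $u$ is a complex variable, $x=\exp(2\pi iu)$ and
$\theta=x\,d/dx=(2\pi i)^{-1}d/du$. Put
\[
z(u)=\frac2{1+\sqrt{1+4x}},\qquad\text{so that}\qquad 1-z=xz^2 .
\]
Since $z(0)=(\sqrt5-1)/2$, we may fix $0<\rho_0<1/100$ such that
$0<\operatorname{Re}z(u)<1$ for $|u|<\rho_0$. We use principal branches.
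Then $\log(1-z)=2\pi iu+2\log z$. Let
$\mathcal L(z)=\operatorname{Li}_2(z)+\frac12\log z\log(1-z)$ be the
Rogers dilogarithm, and define
\[
f(u)=\mathcal L(z(u))+\pi iu\log z(u),\qquad
F(u)=2f(u)+2f(-u)-4\pi^2u^2 .
\]
Differentiation gives $\theta f=\log z$ and
$\theta\log z=\frac12\bigl((1+4x)^{-1/2}-1\bigr)$. Consequently
\begin{equation}\label{eq:second}
\theta^2F=(1+4x)^{-1/2}+(1+4/x)^{-1/2}.
\end{equation}

We recall two results. For an algebraically closed field $\Omega$ of
characteristic zero, with group of roots of unity $\mu$, the
Bloch--Wigner theorem \cite{DS} gives a natural exact sequence
\[
H_3(\SL_2(\Omega);\Z)\longrightarrow\mathcal P(\Omega)
\longrightarrow\textstyle\bigwedge^2(\Omega^*/\mu),
\qquad [z]\longmapsto z\wedge(1-z),
\]
where $\mathcal P(\Omega)$ is the pre-Bloch group. If
$\xi\in H_3(\SL_2(\C);\Z)$ has image $\sum n_j[z_j]$, then Dupont's
theorem \cite{Dupont} gives, in $\bigwedge^2_\Q\C$,
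\begin{equation}\label{eq:dupont}
\sum_jn_j\left(\frac{\log z_j}{2\pi i}\wedge\frac{\log(1-z_j)}{2\pi i}
+1\wedge\frac{\mathcal L(z_j)}{2\pi^2}\right)
=\pm\,1\wedge2\widehat c(\xi).
\end{equation}
The branches at $z_j$ are obtained by continuation along one path from
$1/2$.

\begin{proposition}\label{prop:periods}
For every rational $t$ with $|t|<\rho_0$, we have $F(t)\in V$.
\end{proposition}
\begin{proof}
The number $z(t)$ is algebraic, and $1-z(t)$ is a root of unity times
$z(t)^2$. Hence $[z(t)]$ is the image of a class
$\xi\in H_3(\SL_2(L);\Z)$, for some number field $L\subset\C$ which is
Galois over $\Q$. Let $\iota$ be complex conjugation on $L$, and put
$K=L\cap\R$. The class $\eta=\xi+\iota_*\xi$ has image
$[z(t)]+[z(-t)]$. The term of \eqref{eq:dupont} belonging to $z(t)$ is
\[
\frac{\log z(t)}{2\pi i}\wedge t+1\wedge\frac{\mathcal L(z(t))}{2\pi^2}
=1\wedge\frac{f(t)}{2\pi^2}.
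\]
Therefore $4\pi^2\widehat c(\eta)\equiv\pm(f(t)+f(-t))\pmod{\pi^2\Q}$.

It remains to descend $\eta$ to $K$. By \eqref{eq:BY}, taking volumes
identifies $H_3(\SL_2(L);\R)$ with the real functions on $\Hom(L,\C)$
which change sign under $\sigma\mapsto\bar\sigma$. The same holds for
$K$, and the map from $K$ to $L$ is pullback under restriction of
embeddings. The function of $\eta$ is invariant under
$\sigma\mapsto\sigma\iota$, so it is such a pullback. Thus $\eta$ comes
from $H_3(\Gamma_K;\R)$, and hence from $H_3(\Gamma_K;\Q)$. Since
$H_1(\Gamma_K;\Q)=0$, the Gysin sequence lifts it to
$H_3(\widetilde\Gamma_K;\Q)$. Lemma~\ref{lem:gv}(i) now gives
$f(t)+f(-t)\in V_K+\pi^2\Q$, and $\pi^2\in V_K$ by
Proposition~\ref{prop:cup}.
\end{proof}

\section{Zero estimates and a Schwarz lemma}\label{sec:estimates}
Fix an integer $m\ge1$. Choose an integer $Q_0$ such that $\rho=1/Q_0$
satisfies $(m+9)\rho<\rho_0$, and put $\Delta=\{|u|\le8\rho\}$. In this
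section $C$ and $c$ denote positive constants depending only on $m$ and
$\rho$. For $1\le j\le m$, set
\[
\begin{gathered}
\xi_j=\exp(2\pi ij\rho),\qquad R_j=(1+4\xi_jx)^{1/2},\qquad
R_j^*=(1+4/(\xi_jx))^{1/2},\qquad a_j=1/R_j+1/R_j^*,\\
F_j(u)=F(u+j\rho),\qquad \Phi_j(u,\tau)=F_j(u)-(u-\tau)F_j'(u).
\end{gathered}
\]
Write $\Phi=(\Phi_1,\ldots,\Phi_m)$. It is holomorphic in $u$ near
$\Delta$ and affine in $\tau$. By \eqref{eq:second},
\begin{equation}\label{eq:Phi}
\Phi_j(t,t)=F_j(t),\qquad
\theta\,\Phi_j(u,t)=-2\pi i(u-t)\,a_j .
\end{equation}

\subsection{Taylor coefficients}
Let $t\in(0,\rho]$ be rational. Put $\zeta=\exp(2\pi it)$ and use the
local coordinate $X=x/\zeta-1$. Then
\begin{equation}\label{eq:G}
\Phi_j(u,t)=F_j(t)+G_{j,t}(X),\qquad
G_{j,t}(X)=-\int_0^X\log(1+X)\,\frac{a_j}{1+X}\,dX .
\end{equation}
The coefficients of $G_{j,t}$ are algebraic: the correction term in
$\Phi_j$ has removed the logarithm $F_j'(t)$. They belong to the field
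generated by $\zeta$, the $\xi_j$ and the $2m$ square roots
$R_j(t),R_j^*(t)$. Write $G_t=(G_{1,t},\ldots,G_{m,t})$.

\begin{lemma}\label{lem:size}
Let $n,T\ge1$. This field contains a nonzero algebraic integer $D$ with
the following property. The number $D$, and its products with the
coefficients of $X^i$ in $(1+X)^bG_t^\alpha$ for $0\le i,b\le T$ and
$|\alpha|\le n$, are algebraic integers all of whose conjugates have
modulus at most $\exp(CnT)$.
\end{lemma}
\begin{proof}
With $\varepsilon=\xi_j\zeta$, we have
\[
a_j=\frac1{R_j(t)}\Bigl(1+\frac{4\varepsilon X}{1+4\varepsilon}\Bigr)^{-1/2}
+\frac{(1+X)^{1/2}}{R_j^*(t)}
\Bigl(1+\frac{\varepsilon X}{4+\varepsilon}\Bigr)^{-1/2}.
\]
All conjugates of $1+4\varepsilon$ and $4+\varepsilon$ have modulus
between $3$ and $5$. Put $b_j=4(1+4\varepsilon)(4+\varepsilon)$. The
coefficient of $X^i$ in $a_j/(1+X)$ has conjugates bounded by $C^{i+1}$,
and becomes integral after multiplication by $b_j^{i+1}$. The logarithm
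and the integration each add a denominator dividing
$\operatorname{lcm}(1,\ldots,T)\le C^T$. We may therefore take
$D=\bigl(\operatorname{lcm}(1,\ldots,T)^2\prod_jb_j^T\bigr)^n$.
\end{proof}

\subsection{The zero estimate}
Let $\mathbb F$ be the field generated over $\C(x)$ by the $R_j$ and
$R_j^*$. Each radicand has a simple zero at which the others are finite
and nonzero. Thus $\mathbb F/\C(x)$ has degree $4^m$, and its
automorphisms change the signs of these roots independently. Let
$\mathscr C$ be the compact Riemann surface with function field
$\mathbb F$.

\begin{lemma}\label{lem:independent}
For every $t$, the functions $\Phi_1(\cdot,t),\ldots,\Phi_m(\cdot,t)$ are
algebraically independent over $\C(x)$.
\end{lemma}
\begin{proof}
We use the Ostrowski--Kolchin theorem \cite{Kolchin} for a differential
field of meromorphic functions on a disc, containing $\C$. It says that
if primitives of elements of the field are algebraically dependent over
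it, then a non-trivial $\C$-linear combination of them belongs to the
field.

The function $\ell=2\pi i(u-t)$ is transcendental over $\mathbb F$.
If the assertion fails, \eqref{eq:Phi} gives $g\in\mathbb F(\ell)$ with
$\theta g=\ell\sum_jc_ja_j$, where the constants $c_j$ are not all zero.
The automorphism $\ell\mapsto\ell+1$ commutes with $\theta$, so
$b=g(\ell+1)-g(\ell)$ satisfies $\theta b=\sum_jc_ja_j$. Applying the
theorem to $b$ and $\ell$, we find a constant $\beta$ with
$b_0=b-\beta\ell\in\mathbb F$. Let $\sigma_j$ change the sign of $R_j$
alone. Then
\[
d(b_0-\sigma_jb_0)=2c_j\frac{dx}{xR_j}.
\]
The form $dx/(xR_j)$ has nonzero residues above $x=0$. Hence every $c_j$
vanishes, a contradiction.
\end{proof}

\begin{proposition}\label{prop:zero}
Let $0\ne P\in\C[x,Y_1,\ldots,Y_m]$ have degree at most $T$ in $x$ and
total degree at most $n$ in $Y$. Let $\cT\subset(0,\rho]$ be finite.
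For each $t\in\cT$ choose any $y_t\in\C^m$, and put
$g_t(u)=P(x,\Phi(u,t)+y_t)$. With $M=(n+1)^{m+1}$,
\[
\sum_{t\in\cT}(\ord_tg_t-M)\le4^mMT+C_{m,n},
\]
where $C_{m,n}$ does not depend on $P$ or $T$.
\end{proposition}
\begin{proof}
Regard $\Pi(\tau,y)=P(x,\Phi(u,\tau)+y)$ as a polynomial of degree at
most $n$ in $(\tau,y)$. Its coefficients span a space $\mathcal V$ of
functions of $u$, of dimension at most $M$. Every $g_t$ lies in
$\mathcal V$ and is nonzero by Lemma~\ref{lem:independent}. Let $W\ne0$
be the Wronskian of a basis of $\mathcal V$ with respect to $\theta$.
Choosing a basis which contains $g_t$ gives $\ord_tW\ge\ord_tg_t-M$.

Let $\Sigma\subset\mathscr C$ consist of the zeros and poles of $x$ and
of the radicands. The disc $\Delta$ embeds in
$\mathscr C\setminus\Sigma$, and the $F_j$ continue along every path in
this surface. Since $\theta^2F_j$ is single-valued, a loop replaces $u$
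by $u+N$ and $F_j$ by $F_j+\beta_ju+\gamma_j$, with constants
$N,\beta_j,\gamma_j$. It therefore replaces $\Pi(\tau,y)$ by
\[
\Pi\bigl(\tau-N,\ y+\gamma+\beta(\tau-N)\bigr).
\]
This substitution is unipotent on polynomials of degree at most $n$.
Thus the loop preserves $\mathcal V$ and acts on it with determinant
one, and $W$ is single-valued on $\mathscr C\setminus\Sigma$.

The functions $u,F_j,F_j'$ are iterated primitives of rational forms, so
they have moderate growth at $\Sigma$. If $\varpi$ is a local parameter
at a point of $\Sigma$, the elements of $\mathcal V$ and their first $M$
derivatives are $O(|\varpi|^{-B}\max(1,|x|)^T)$ in sectors, with an
exponent $B$ independent of $P$ and $T$. Hence $W$ is meromorphic on
$\mathscr C$. Since $x$ has degree $4^m$, it has at most
$4^mMT+C_{m,n}$ poles, and equally many zeros.
\end{proof}

\subsection{Vanishing with a polynomial parameter}
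For a positive multiple $Q$ of $Q_0$ and a large integer $q$, define the
set of \emph{nodes}
\[
\cT=\cT(Q,q)=(0,\rho]\cap
\Bigl\{\frac a{Qb}:a\in\Z,\ 1\le b\le q\Bigr\}.
\]
Distinct nodes are at distance at least $1/(Qq^2)$. Their number is
$k=\rho Q\sum_{b\le q}\phi(b)$, where $\phi$ is Euler's function. Hence
\begin{equation}\label{eq:nodes}
\rho Qq^2/4\le k\le Qq^2 .
\end{equation}

\begin{proposition}\label{prop:schwarz}
Let $q$ be sufficiently large and $1\le n\le q$. Let
$\Psi(u,\tau)=\sum_{i=0}^n\psi_i(u)\tau^i$ be holomorphic in $u$ near
$\Delta$, and put $\psi=(\psi_0,\ldots,\psi_n)$. Suppose that
$\Psi(\cdot,t)$ vanishes to order at least $T$ at $t$, for every
$t\in\cT$. If $T\ge T_0(\cT,n)$, then
\[
\sup_{|u|\le2\rho}\|\psi\|\le\exp(-cQq^2T/n)\,\sup_\Delta\|\psi\| .
\]
\end{proposition}
\begin{proof}
We may assume that $\sup_\Delta\|\psi\|=1$. The function
$v=\log\|\psi\|$ is subharmonic; let $\mu$ be its Riesz measure. Terms
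$O(1)$ below depend only on $\cT$ and $n$.

Put $r=16n/(Qq^2)$, so that $10r\le\rho$ for $q\ge160$. At most
$2\rho/r$ of the intervals $(ar,(a+1)r]$, $a\in\Z$, meet $(0,\rho]$.
By \eqref{eq:nodes}, those with at most $n$ nodes contain at most $k/2$
nodes in total. No interval contains more than $17n$ nodes. Thus at least
$k/(34n)$ intervals contain $n+1$ nodes or more. Retaining one residue
class of $a$ modulo $21$, we obtain at least $cQq^2/n$ such intervals for
which the discs $B=\{|u-ar|<10r\}$ are disjoint. These discs lie in
$\{|u|\le2\rho\}$.

Fix one of them, and let $H$ be the Poisson integral of $v|_{\partial B}$.
If $t$ is a node of its interval and $|u-ar|=r$, the Green function of
$B$ at $(u,t)$ is at least $\log4$. Since
$\log|\Psi(\cdot,t)|\le v+O(1)$, the Poisson--Jensen formula gives
\[
\log|\Psi(u,t)|\le H(u)-T\log4+O(1).
\]
Lagrange interpolation in $\tau$ at $n+1$ nodes gives the same bound for
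$v(u)$. The mean of $H$ on $|u-ar|=r$ equals the mean of $v$ on
$\partial B$. By Jensen's formula, the means of $v$ on the two circles
differ by at most $\mu(B)\log10$. Hence $\mu(B)\ge T/2$ for large $T$.

Summing gives $\mu\{|u|\le2\rho\}\ge cQq^2T/n$. The Green function of
$\Delta$ is at least $\log2$ at every pair of points of
$\{|u|\le2\rho\}$. The Riesz representation of $v\le0$ now proves the
estimate.
\end{proof}

\section{Elimination and the dimension of the period space}
\label{sec:elimination}
\begin{theorem}\label{thm:dimension}
The numbers $F(t)$, for rational $t$ with $0<t<\rho_0$, span a rational
vector space of infinite dimension.
\end{theorem}

Suppose instead that their span $V_0$ is generated by $s\ge1$ numbers.
We use the notation of Section~\ref{sec:estimates} with an integer
$m>s$, to be chosen in terms of $s$. The constants $C,c$ may now depend
on $s$ as well.

The \emph{height} of a family of algebraic numbers $\alpha_i$ is the
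absolute logarithmic Weil height of $(1:\alpha_1:\alpha_2:\cdots)$. The
height of a polynomial is that of its coefficients. We use three standard
facts \cite{Waldschmidt}. Evaluating fixed integer polynomials of degree
at most $b$ on a family of height $h$ gives a family of height at most
$bh+O(1)$. A nonzero element $\alpha$ of height $h$ in a number field
$K\subset\C$ satisfies Liouville's inequality
\begin{equation}\label{eq:liouville}
\bigl|\log|\alpha|\bigr|\le[K:\Q]\,h .
\end{equation}
Finally, by Siegel's lemma, at most $N/2$ homogeneous linear equations in
$N$ unknowns, with integer coefficients bounded by $B\ge1$, have a
nonzero integer solution bounded by $NB$.

\begin{definition}\label{def:system}
Let $0\le r\le s$, let $Q$ be a positive multiple of $Q_0$, and let
$\delta\ge2$ and $\lambda>0$. An \emph{approximating system} of type
$(r,Q,\delta,\lambda)$ consists of a point $\omega\in\C^s$ whose
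coordinates span $V_0$, and a number field $K\subset\C$ containing
$\exp(2\pi i/Q)$, with $[K:\Q]\le\delta Q$, such that for arbitrarily
large $h$ there exist:
\begin{enumerate}[(i)]
\item polynomials $f_i\in K[w_1,\ldots,w_i]$, $r<i\le s$, of total degree
at most $\delta$ and height at most $h$, with $f_i$ monic of positive
degree in $w_i$;
\item a common zero $\omega'\in\C^s$ of these polynomials with
$\|\omega-\omega'\|\le\exp(-\lambda Qh)$.
\end{enumerate}
\end{definition}

For $r=s$ there are no polynomials, and we may take $\omega'=\omega$.
Thus a system of type $(s,Q_0,2,\lambda)$ exists for every $\lambda$.

Given $Q$ and $q$, let $n=n(Q,q)$ be the least integer $n\ge2$ with
\begin{equation}\label{eq:n}
\binom{n+m}m\ge2\cdot4^m\,qk\,(n+1)^s ,
\end{equation}
where $k=\#\cT(Q,q)$. Then
\begin{equation}\label{eq:nbound}
n^{m-s}\le Cqk\le CQq^3 ,
\end{equation}
and $n$ tends to infinity with $q$, uniformly in $Q$.

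\begin{proposition}\label{prop:step}
There are an integer $\kappa\ge3$ depending only on $s$, and a number
$q_0$ depending only on $s,m,\rho$, with the following property.
Suppose that a system of type $(r,Q,\delta,\lambda)$ exists. Let
$q\ge q_0$, put $\delta'=(\delta n)^\kappa$, and assume that
\begin{equation}\label{eq:hyp}
\log Q\le q,\qquad (\delta')^{8s+16}\le q,\qquad \lambda\ge q^7 .
\end{equation}
Then $r\ge1$, and there is a system of type $(r-1,Q',\delta',q^{1/2})$
with $Q'\le Qq$.
\end{proposition}
\begin{proof}
Let $h$ tend to infinity through the values in
Definition~\ref{def:system}, and put $T=\lceil h\rceil$. Terms $O(1)$ may
depend on all the fixed data, but not on $h$. We take $q_0$ large enough
for $n$ to exceed each of the constants $C$ and $4^m$ below.

\smallskip
\emph{The auxiliary polynomial.}
For each node $t$, choose rational linear forms $r_{1,t},\ldots,r_{m,t}$
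in $w=(w_1,\ldots,w_s)$ such that $F_j(t)=r_{j,t}(\omega)$, and write
$r_t$ for this tuple. These forms are fixed, so their heights are $O(1)$.
Write $t=a/(Qb)$ with $b\le q$, and let $K_t$ be generated over $K$ by
$\exp(2\pi i/(Qb))$ and the $2m$ numbers $R_j(t),R_j^*(t)$. Then
\begin{equation}\label{eq:degree}
[K_t:K]\le4^mb,\qquad [K_t:\Q]\le\delta'Qb\le\delta'Qq .
\end{equation}

We seek $P\in\mathcal O_K[x,Y_1,\ldots,Y_m]$, of degree less than $T$ in
$x$ and at most $n$ in $Y$. At each node, expand
\[
P\bigl(\zeta(1+X),\ r_t(w)+G_t(X)\bigr)
=\sum_{i\ge0}\gamma_{t,i}(w)X^i,\qquad \gamma_{t,i}\in K_t[w],
\quad\deg\gamma_{t,i}\le n .
\]
We require that $\gamma_{t,i}=0$ for all $t\in\cT$ and $i<T$. Clear
denominators separately at each node by Lemma~\ref{lem:size}, and use
integral bases of $K$ and the $K_t$. This gives at most
$kT(n+1)^s4^mq[K:\Q]$ equations with integer coefficients of size
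$O(\exp(CnT))$, in $T\binom{n+m}m[K:\Q]$ unknowns. By \eqref{eq:n} and
Siegel's lemma, there is a solution $P\ne0$ whose coefficients have all
their conjugates bounded by $\exp(CnT)$.

Put
\[
g_t(u)=P\bigl(x,\ \Phi(u,t)+r_t(\omega'-\omega)\bigr)
=\sum_i\gamma_{t,i}(\omega')X^i,\qquad
T'=\min_{t\in\cT}\ord_tg_t .
\]
Proposition~\ref{prop:zero} and \eqref{eq:nbound} give
$T'\le Cqn^{s+1}T+O(1)$. Hence, by \eqref{eq:hyp},
\begin{equation}\label{eq:Tprime}
T\le T'\le q^2T .
\end{equation}
Choose a node $t_0$ at which the minimum is attained, and put
$\gamma=\gamma_{t_0,T'}$ and $K'=K_{t_0}$. Then $\gamma(\omega')\ne0$,
and $\gamma$ has height at most $CnT'$ by Lemma~\ref{lem:size}. We
measure all estimates in units of
\[
U=QqT'.
\]
By \eqref{eq:hyp} and \eqref{eq:Tprime},
\begin{equation}\label{eq:close}
\|\omega-\omega'\|\le\exp(-q^4U/2).
\end{equation}

\smallskip
\emph{The analytic estimate.}
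The function $\Psi(u,\tau)=P(x,\Phi(u,\tau))$ has degree at most $n$ in
$\tau$, and its coefficients are bounded on $\Delta$ by $\exp(CnT)$.
By \eqref{eq:close}, $|\Psi(\cdot,t)-g_t|\le\exp(-q^4U/3)$ on $\Delta$
for every node $t$. Put $\Lambda(u)=\prod_{t\in\cT}(u-t)^{T'}$ and
\[
E(u)=\sum_{t\in\cT}\frac1{2\pi i}\oint_{|v-t|=1/(3Qq^2)}
\bigl(\Psi(v,t)-g_t(v)\bigr)
\frac{\Lambda(v)-\Lambda(u)}{(v-u)\Lambda(v)}\,dv .
\]
By Hermite's interpolation formula, $E$ agrees with $\Psi(\cdot,t)-g_t$
modulo $(u-t)^{T'}$ at each node $t$. On the contours,
$|\Lambda|^{-1}\le(3Qq^2)^{kT'}\le\exp(2q^2U)$, while
$|\Lambda'|\le kT'$ on $\Delta$. Thus $|E|\le\exp(-qU)$ on $\Delta$.

Proposition~\ref{prop:schwarz} applies to $\Psi-E$ with order $T'$. It
gives
\[
\sup_{|u|\le2\rho}|g_{t_0}|\le\exp(CnT-cqU/n)+2\exp(-qU).
\]
The leading Taylor coefficient of $g_{t_0}$ at $t_0$ is
$(2\pi i)^{T'}\gamma(\omega')$. Since $n\le q^{1/24}$, Cauchy's
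inequality on a circle of radius $\rho$ yields
\begin{equation}\label{eq:small}
0<|\gamma(\omega')|\le\exp(-q^{7/8}U).
\end{equation}

\smallskip
\emph{Elimination.}
The algebra $K'[w]/(f_{r+1},\ldots,f_s)$ is free over
$K'[w_1,\ldots,w_r]$, with a basis of at most $\delta^s$ monomials. Let
$\chi(Z)$ be the characteristic polynomial of multiplication by $\gamma$.
Its matrix is computed by dividing polynomials of degree at most
$n+s\delta$ successively by $f_s,\ldots,f_{r+1}$. Division of a
polynomial of degree $b$ by one $f_i$ takes at most $b$ steps. Each step
raises the total degree by at most $\delta$, and the degree in the
coefficients of $f_i$ by at most one. Taking the determinant, we find
$\kappa=\kappa(s)$ such that $\chi$ has degree at most
$(\delta n)^{\kappa-2}$ both in $w_1,\ldots,w_r$ and in the coefficients
of $\gamma$ and the $f_i$. The latter have joint height at most $CnT'$.
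Hence $\chi$ has degree at most $\delta'$ in $w$ and height at most
$\delta'T'$. By \eqref{eq:liouville} and \eqref{eq:degree}, its nonzero
numerical coefficients have modulus between $\exp(-\delta'^2U)$ and
$\exp(\delta'^2U)$.

Let $N\in K'[w_1,\ldots,w_r]$ be the lowest nonzero coefficient of $\chi$
as a polynomial in $Z$. Evaluate the identity $\chi(\gamma)=0$ at
$\omega'$, and divide by the corresponding power of
$\gamma(\omega')\ne0$. By \eqref{eq:small},
\begin{equation}\label{eq:N}
|N(\omega')|\le\exp\bigl(-q^{7/8}U+\delta'^2U+O(1)\bigr).
\end{equation}
This is smaller than $\exp(-\delta'^2U)$. Therefore $N$ is not constant,
and in particular $r\ge1$.

Choose integers $0\le b_i\le\delta'$, $i<r$, such that the top
homogeneous part of $N$ is nonzero at $(b_1,\ldots,b_{r-1},1)$.
Substitute $w_i+b_iw_r$ for $w_i$, $i<r$, and transform $\omega$ and
$\omega'$ accordingly. This change is unimodular, so the coordinates of
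$\omega$ still span $V_0$. It changes heights by $O(1)$ and preserves the
degrees and the form of the $f_i$. The leading coefficient of $N$ in
$w_r$ is now a nonzero constant; divide by it to obtain $f_r$. The
polynomials $f_r,\ldots,f_s$ have degree at most $\delta'$ and height at
most $h'=2\delta'T'$. Their coefficients are bounded by
$\exp(2\delta'^2U)$, and \eqref{eq:N} gives
$|f_r(\omega')|\le\exp(-q^{7/8}U/2)$.

\smallskip
\emph{The new common zero.}
If a monic polynomial of degree at most $\delta'$ has modulus at most
$\varepsilon<1$ at a point, then it has a root within distance
$\varepsilon^{1/\delta'}$ of that point. Put $\omega''_i=\omega'_i$ for
$i<r$. For $i=r,\ldots,s$ in turn, we choose a root $\omega''_i$ of
$f_i(\omega''_1,\ldots,\omega''_{i-1},\cdot\,)$ such that
\[
|\omega''_i-\omega'_i|\le\exp\bigl(-q^{7/8}U/(2\delta')^{i-r+1}\bigr).
\]
For $i=r$ this follows from the bound on $f_r(\omega')$. For $i>r$, the
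equality $f_i(\omega')=0$ and the preceding choices give
\[
\log|f_i(\omega''_1,\ldots,\omega''_{i-1},\omega'_i)|
\le-\frac{q^{7/8}U}{(2\delta')^{i-r}}+2\delta'^2U+O(1)
\le-\frac{q^{7/8}U}{2(2\delta')^{i-r}},
\]
where the last inequality uses $\delta'^{s+2}\le q^{1/8}$. The required
root therefore exists.

Write $t_0=a/(Qb)$ as above and put $Q'=Qb$. Then
$q^{1/2}Q'h'\le2\delta'q^{1/2}U$. Together with \eqref{eq:close} and
\eqref{eq:hyp}, our estimates give
$\|\omega-\omega''\|\le\exp(-q^{1/2}Q'h')$. There are finitely many
possibilities for $t_0$ and the $b_i$, so one choice occurs for
arbitrarily large $h$. With \eqref{eq:degree}, this gives the asserted
system over $K'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dimension}]
Since $\kappa$ depends only on $s$, we may choose $m$ with
\[
m-s\ge10\cdot14^s\,(8s+16)(2\kappa)^{s+1}.
\]
For a large integer $B$, put $q^{(i)}=B^{14^{s-i}}$, $0\le i\le s$. Thus
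$(q^{(i)})^{1/2}=(q^{(i+1)})^7$. Start with a system of type
$(s,Q_0,2,(q^{(0)})^7)$, and apply Proposition~\ref{prop:step} with
$q=q^{(0)},\ldots,q^{(s)}$ in turn.

We verify \eqref{eq:hyp}. The condition on $\lambda$ holds by the choice
of the $q^{(i)}$. At every stage $Q\le(q^{(0)})^2$, so that
$\log Q\le B\le q$. By \eqref{eq:nbound},
$n\le n_*:=C(q^{(0)})^{5/(m-s)}$. Inductively, the value of $\delta'$ at
stage $i$ is at most $n_*^{(2\kappa)^{i+1}}$. Our choice of $m$ gives
$(\delta')^{8s+16}\le CB^{1/2}\le q$ for large $B$.

After $s$ applications we have a system with $r=0$. The last application
asserts that $r\ge1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem C]
Proposition~\ref{prop:periods} and Theorem~\ref{thm:dimension} show that
$V$ has infinite dimension. By Lemma~\ref{lem:gv}(iii) and
Proposition~\ref{prop:cup}, it is a countable union of subspaces of
finite dimension.
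\end{proof}

\section{Applications to foliated cobordism}\label{sec:applications}
Theorems~B and~C give non-trivial cycles of analytic Haefliger
structures. To obtain foliations of closed manifolds of dimension exactly
$3d$, we include the class $u$ of Proposition~\ref{prop:cup} as one factor
of the cup product.

\begin{proof}[Proof of Theorem A]
By Theorem~C and Lemma~\ref{lem:gv}(iii), the integer $l$ in
Proposition~\ref{prop:cup} can be made arbitrarily large. Take $l\ge d-1$
and a subset $I\subset\{1,\ldots,l\}$ with $d-1$ elements. There is a
class in $H_{3d-1}(\Gamma_K;\Q)$ on which $\eu\cdot x_I$ is nonzero and
$\eu\cdot x_J$ vanishes for every other subset $J$ of the same size. By
Thom's theorem, a nonzero multiple of this class is represented by a
closed oriented manifold $N$ with a homomorphism $\pi_1N\to\Gamma_K$. We
may take $N$ connected and real analytic. Put
\[
M=(\widetilde N\times S)/\pi_1N .
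\]
This is a closed oriented analytic manifold of dimension $3d$. Its
horizontal foliation $\cF$ is analytic, co-oriented and transversely
projective. The classifying map of $\cF$ factors through
$E\Gamma_K\times_{\Gamma_K}S\simeq B\widetilde\Gamma_K$.

Products of $d$ classes $p^*x_i$ vanish on $M$, because $\dim N<3d$.
For $|J|=d-1$, integration along the fibre gives
\[
\langle u\cdot p^*x_J,[M]\rangle=\pm\langle\eu\cdot x_J,[N]\rangle .
\]
Thus $\GV_d(M,\cF)$ is a nonzero rational multiple of
$\pi^2\wedge\bigwedge_{i\in I}v_i$. As $I$ varies, these give
$\binom l{d-1}$ independent values. This number is unbounded when
$d\ge2$.
\end{proof}

\begin{corollary}
Let $d\ge2$.
\begin{enumerate}[(i)]
\item Real analytic foliations generate a subgroup of infinite rank in
the cobordism group of smooth co-oriented codimension-one foliations of
closed oriented $3d$-manifolds.
\item The map $H_{3d}(\BG^\omega;\Q)\to H_{3d}(\BG^\infty;\Q)$ has
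infinite rank.
\item The map
$H_{3d-1}(\operatorname{Diff}^\omega_+S^1;\Q)\to
H_{3d-1}(\operatorname{Diff}^\infty_+S^1;\Q)$ has infinite rank.
\end{enumerate}
\end{corollary}
\begin{proof}
The invariant $\GV_d(M,\cF)$ depends linearly on the image of $[M]$ in
$H_{3d}(\BG^\infty;\Q)$, and this image is invariant under foliated
cobordism. Theorem~A therefore gives (i) and (ii). For (iii), use the
Gysin map of the universal flat smooth circle bundle, followed by the
classifying map of its horizontal foliation and by $\GV_d$. The
resulting homomorphism
$H_{3d-1}(\operatorname{Diff}^\infty_+S^1;\Q)\to\bigwedge^d_\Q\R$ sends
the analytic cycle $[N]$ constructed above to $\GV_d(M,\cF)$.
\end{proof}

\end{document}
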